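\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\re}{Re}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ca}{\mathord{\cap}}
\newcommand{\Cu}{\mathord{\cup}}

\begin{document}
\title[Irreducible hyperfinite subfactors]{Irreducible hyperfinite subfactors
of type $A_\infty$ for all index values $\lambda\ge5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every real number $\lambda\ge5$ the hyperfinite $II_1$ factor
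$R$ has an irreducible subfactor of index $\lambda$ with principal graph
$A_\infty$. The largest half-lines known before were $[16,\infty)$ for
irreducible subfactors and $[20,\infty)$ for subfactors of type $A_\infty$.

We start from a subfactor given by a free construction. Inside an ultrapower we
maximize a quadratic function on a unitary group, and we show that the maximizer
solves the bi-unitarity equations. It follows that the free subfactor, tensored
with $R$, has the same approximate laws as a hyperfinite inclusion built on a
graph. A generic law of this kind gives the required subfactor.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction and definitions}

In this paper we construct, for every real $\lambda\ge5$, a subfactor of the
hyperfinite $II_1$ factor $R$ which has index $\lambda$ and whose higher relative
commutants are generated by the Jones projections (Corollary \ref{main}).

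The problem of finding the indices of irreducible subfactors of $R$ goes back to
\cite{Jo}. For non-hyperfinite factors, Popa \cite{Po1} realized the graph
$A_\infty$ at every index greater than $4$. R\u adulescu \cite{Ra} and
Shlyakhtenko and Ueda \cite{ShUe} did so in $\cL(F_\infty)$, and Popa and
Shlyakhtenko \cite{PoSh} extended this to every standard lattice. By the
isomorphism announced in \cite{OAI}, the same then holds in every free group
factor.

For $R$, the examples of index greater than $4$ came for a long time from
particular commuting squares or group actions (see \cite{Sc}, \cite{Bi},
\cite{BiCa}). Kitamura \cite{Ki} realized $A_\infty$ at all integer indices
$\ge4$. The closest earlier results are those of Wan and Wu \cite{WW}, who obtain
irreducible subfactors of $R$ at every index $\lambda\ge16$, and of Bisch and
Nicoara \cite{BiNi}, who obtain the graph $A_\infty$ for $\lambda\ge20$. Both rest
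on explicit approximate commuting squares, for graphs with many leaves.

We do not write down any commuting square. In Section 1 we show that it suffices
to find one vector which is both unitary and self-adjoint, in a sense defined
below. This uses the semicircular model of Guionnet, Jones and Shlyakhtenko
\cite{GJS}, the graphs of Shearer \cite{She}, and a Baire category argument of the
kind used in the model theory of $II_1$ factors. In Section 2 we choose a unitary
vector as close as possible to its adjoint, and prove that it is self-adjoint. The
expectation that such a problem has no spurious local maxima was formulated, for
Hadamard matrices, by Banica and Nechita \cite{BaNe}. The perturbations that we
use are suggested by the shift in Vergnioux's quantum Cayley trees \cite{Ve}.

Popa asked in \cite{Po2} whether the indices of irreducible subfactors of $R$ are
exactly the squared norms of bipartite graphs. By \cite{She}, a positive answer
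would give the half-line $[2+\sqrt5,\infty)$. We do not reach this endpoint, and
we prove no restriction on the indices close to $4$.

We now fix the notation. Let $\lambda=\delta^2>4$ and $\delta=q+q^{-1}$, with
$0<q<1$. Put $d_{-1}=0$, $d_0=1$, $d_{n+1}=\delta d_n-d_{n-1}$. The ratios
$d_{n-1}/d_n$ increase to $q$. We fix a free ultrafilter $\omega$ on $\mathbb N$.
Scalar products are linear in the second variable.

Let $(B,\tau)$ be a tracial von Neumann algebra. A \emph{$\delta$-bimodule} over
$B$ is a right Hilbert $B$-module $H$, with a normal left action of $B$, a finite
basis $(\zeta_i)$ (so $\xi=\sum\zeta_i\langle\zeta_i|\xi\rangle$ for all $\xi$),
and an antilinear involution such that
\[
(a\xi b)^*=b^*\xi^*a^*,\qquad
\tau\langle\xi|\eta\rangle=\tau\langle\eta^*|\xi^*\rangle,\qquad
\sum_i\langle\zeta_i^*|\zeta_i^*\rangle=\delta1 .
\]
We put $\langle\xi,\eta\rangle=\tau\langle\xi|\eta\rangle$, and the norm of a
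vector always refers to this scalar product. We write $H^n$ for the $n$-th tensor
power over $B$, and $\xi\eta$ for $\xi\otimes\eta$. The map
$\Ca(\xi\eta)=\langle\xi^*|\eta\rangle$ and its adjoint, given by the central
vector $\Cu=\sum\zeta_i\zeta_i^*$, satisfy the zigzag relations and
$\Ca\Cu=\delta$. Thus Temperley--Lieb diagrams act on the powers of $H$. Let $f_n$
be the Jones--Wenzl projection and $H_n=f_nH^n$. Wenzl's formula \cite{We} says that
\begin{equation}\label{wenzl}
H\otimes H_n=H_{n+1}\oplus\iota H_{n-1},\qquad
\iota=(d_{n-1}/d_n)^{1/2}(1\otimes f_n)(\Cu\otimes1),
\end{equation}
where $\iota$ is an isometry. We write $a=a^++\iota a^-$ for this decomposition, so
that $a^-=(d_{n-1}/d_n)^{1/2}(\Ca\otimes1)a$.

By $\End$ we mean right module maps. They carry the trace
$\Tr(|\xi\rangle\langle\eta|)=\langle\eta,\xi\rangle$. For $T\in\End(H_k)$ and
$k\le n$ we have the usual formulas
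\begin{equation}\label{ptr}
\Tr(f_n)=d_n,\qquad \Tr(T\otimes1_H)=\delta\Tr(T),\qquad
\Tr((T\otimes1)f_n)=\frac{d_n}{d_k}\Tr(T).
\end{equation}
We identify $\End(H)$ with $H^2$ by $|\xi\rangle\langle\eta|=\xi\eta^*$. The
\emph{inclusion associated with $H$} is $B\subseteq\End(H)$, with the trace
$\delta^{-1}\Tr$ and the expectation $\delta^{-1}\Ca$. We say that $H$ has
\emph{type $A_\infty$} if $B$ is a $II_1$ factor and all the bimodules $H_n$ are
irreducible. They are then pairwise inequivalent, since their dimensions differ,
and the associated subfactor has index $\lambda$ and principal graph $A_\infty$.

An \emph{embedding} of $\delta$-bimodules is a trace preserving embedding of the
algebras, together with a bimodule map that preserves $\langle\,|\,\rangle$ and the
involution. The image of a basis is a basis, because it defines a projection of
trace $\delta$. So an embedding preserves $\Cu$, and gives a commuting square of
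the associated inclusions. If $H$ is a $\delta$-bimodule, so are its ultrapower
$H^\omega$ over $B^\omega$ and the exterior product $C\boxtimes H$ over
$C\bar\otimes B$, for any tracial $C$.

Finally, let $H$ have type $A_\infty$ over a factor $N$. Put
\[
A=(N\bar\otimes N)^\omega,\qquad Z^{m,n}=(H^m\boxtimes H^n)^\omega,\qquad
Z_{m,n}=(H_m\boxtimes H_n)^\omega .
\]
Then $Y=Z^{1,0}$ and $X=Z^{0,1}$ are $\delta$-bimodules over $A$, and
$Z^{m,n}=Y^m\otimes X^n=X^n\otimes Y^m$. There are two commuting actions of the
diagrams, on the $Y$-strings and on the $X$-strings, which we distinguish by
subscripts.

The $Z_{m,n}$ are irreducible and pairwise inequivalent. Indeed, intertwiners
correspond to central vectors, and the central vectors of an exterior product form
the tensor product of the spaces of central vectors. The ultrapower adds none: a
vector moved by at most $\varepsilon$ under all unitary conjugations is within
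$\varepsilon$ of a central vector.

For $u\in Z^{m,n}$ let $\rho(u):Y^m\to X^n$ be the right module map defined by
$\rho(\xi\eta^*)=|\xi\rangle\langle\eta|$, where $\xi\in X^n$, $\eta\in Y^m$. Every
right module map has this form, and
\begin{equation}\label{rho}
\langle u,v\rangle=\Tr(\rho(u)^*\rho(v)),\qquad
\rho(uv)=(\rho(u)\otimes1)(\rho(v)\otimes1).
\end{equation}
For $u,v\in Z^{1,1}$ we also have $\rho(u)^*\rho(v)=\Ca_X(u^*v)$ and
$\rho(u)\rho(v)^*=\Ca_Y(uv^*)$. We call $U\in Z^{1,1}$ a \emph{unitary vector} for
$H$ if $\rho(U):Y\to X$ is unitary.

\section{Hyperfinite subfactors derived from a self-adjoint unitary vector}

In this section we reduce the construction of the subfactor to the existence of a
unitary vector with $U=U^*$. We first need a graph. The construction is Shearer's
\cite{She}, and summable eigenvectors were obtained from it by Schou \cite{Sc}. In
our range the proof is short.

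\begin{lemma}\label{graph}
For $\lambda\ge5$ there is a tree $\Gamma$ of bounded degree, with a positive
summable function $\mu$ on its vertices, such that
$\sum_{w\sim v}\mu_w=\delta\mu_v$ for all $v$.
\end{lemma}

\begin{proof}
Take a ray with vertices $0,1,2,\dots$, and attach to the vertex $k$ a number $L_k$
of leaves, each of weight $\mu_k/\delta$. In terms of $s_k=\mu_{k+1}/\mu_k$ the
equations are
\[
s_0=\delta-L_0/\delta,\qquad s_k=\delta-1/s_{k-1}-L_k/\delta .
\]
If $s_{k-1}>q$, then $\delta-1/s_{k-1}>q$. So we can choose inductively integers
$0\le L_k\le\lambda$ with $q<s_k\le q+1/\delta$. If $L_k\ge1$, then
\[
s_{k-1}s_k\le(\delta-1/\delta)(q+1/\delta)-1=1-\frac{q^2(1-q^2-q^4)}{(1+q^2)^2}<1 .
\]
If $L_k=0$, then $s_{k-1}s_k=s_k/(\delta-s_k)$, and $s_k\le q+1/\delta<\delta/2$.
Thus $\sup_k s_{k-1}s_k<1$, and $\mu_k$ decays exponentially.
\end{proof}

Normalize $\mu$ by $\sum\mu_v^2=1$. Let $\cR$ be a copy of $R$, with a finite trace
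$\varphi$ and a partition of unity $(p_v)$ such that $\varphi(p_v)=\mu_v$. For a
$II_1$ factor $\cS\supseteq\cR$, with the extension of $\varphi$, let $\Gamma(\cS)$
be the space of bounded families $\xi_{vw}\in p_v\cS p_w$ indexed by the oriented
edges. It is a bimodule over $\bigoplus_vp_v\cS p_v$. We put
\[
\tau(a)=\sum_v\mu_v\varphi(a_v),\qquad (\xi^*)_{vw}=(\xi_{wv})^*,\qquad
\langle\xi|\eta\rangle=\sum_{v\sim w}(\mu_v/\mu_w)^{1/2}\,(\xi_{vw})^*\eta_{vw}.
\]

Since $\mu_v\le\delta\mu_w$ for $v\sim w$, the projection $p_v$ is the sum of the
ranges of $\lceil\delta\rceil$ partial isometries in $p_v\cR p_w$. Multiply these
by $(\mu_w/\mu_v)^{1/4}$, and group the oriented edges into finitely many classes
of disjoint edges. This gives a finite basis, and the eigenvalue equation says that
$\Gamma(\cS)$ is a $\delta$-bimodule. Its tensor powers are indexed by paths. The
nonzero components of $\Cu$ are $(\mu_w/\mu_v)^{1/2}p_v$, at the paths $(v,w,v)$.

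We next recall the free construction. Let $\cG_n$ be the linear span of the
Temperley--Lieb diagrams with $n$ points at the bottom and any number of points at
the top. The product is juxtaposition, the involution is reflection in a vertical
line, and a closed loop counts $\delta$. For a diagram $T\in\cG_0$, let $\tau(T)$ be
the sum of the scalars obtained by closing its top points with all non-crossing
pairings.

We use the following theorem (\cite{GJS}, \cite{JSW}, and \cite{BHP} for the
unshaded bimodule form). The functional $\tau$ is a positive trace, and $\cG_0$ acts
boundedly in its GNS representation and generates a $II_1$ factor $N$. Define
$\langle S|T\rangle$, for $S,T\in\cG_1$, by joining the two bottom points of $S^*T$.
Then the bounded vectors in the completion of $\cG_1$ form a $\delta$-bimodule of
type $A_\infty$ over $N$. In the rest of this section $H$ denotes this bimodule.

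The next lemma is the semicircular model of \cite{GJS}, in our notation.

\begin{lemma}\label{model}
$H$ embeds in $\Gamma(\cR^\omega)$, and $R\boxtimes H$ embeds in
$\Gamma(\cR)^\omega$.
\end{lemma}

\begin{proof}
Let $D$ be the von Neumann algebra generated by the $p_v$. By \cite{Vo} there is a
semicircular element $S\in\cR^\omega$ free from $D$. Normalize it by
$E_D(SdS)=\varphi(d)1$ for $d\in D$. Put $s_{vw}=(\mu_v\mu_w)^{-1/4}p_vSp_w$. The
operator norm of $p_vSp_w$ is at most $2(\mu_v+\mu_w)^{1/2}$, so $s$ is a
self-adjoint vector in $\Gamma(\cR^\omega)$.

For a diagram $T$ with $k$ top points put $\pi(T)=T(s^{\otimes k})$. This map
respects products, adjoints and caps. By the free Wick formula, applying $E_D$ to
the components of $s^{\otimes k}$ gives the sum of all non-crossing systems of cups
on $k$ points. Hence $\pi$ preserves the trace on $\cG_0$, and it extends by
continuity to an embedding of $H$.

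For the second assertion, note that $R\boxtimes\Gamma(\cR^\omega)$ embeds in
$\Gamma(R\bar\otimes\cR)^\omega$, and that
$\Gamma(R\bar\otimes\cR)\cong\Gamma(\cR)$.
\end{proof}

A self-adjoint unitary vector gives an embedding in the opposite direction.

\begin{lemma}\label{back}
If there is a unitary vector $U=U^*$ for $H$, then $\Gamma(\cR)$ embeds in
$((R\boxtimes H)^\omega)^\omega$.
\end{lemma}

\begin{proof}
Apply the embedding $H\to\Gamma(\cR^\omega)$ to the first factor of $H\boxtimes H$.
Then $U$ has components $U_{vw}\in p_v\widetilde Hp_w$, where
$\widetilde H=(\cR^\omega\boxtimes H)^\omega$. The relations $U=U^*$ and
$\Ca_X(U^*U)=\Cu_Y$ become
\[
(U_{vw})^*=U_{wv},\qquad
\langle U_{vw}|U_{vw'}\rangle=\delta_{w,w'}\,(\mu_v/\mu_w)^{1/2}p_w .
\]
Let $p=\sum_vp_v\otimes p_v\in\cR\bar\otimes\cR$, so that
$(\varphi\otimes\varphi)(p)=1$. By these relations, the formulas
\[
a\mapsto\sum_va_v\otimes p_v,\qquad \xi\mapsto\sum_{v\sim w}\xi_{vw}\otimes U_{vw}
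\]
define an embedding of $\Gamma(\cR)$ in $p(\cR\boxtimes\widetilde H)p$. The latter
embeds in the double ultrapower of $p(\cR\bar\otimes\cR)p\boxtimes H$, and
$p(\cR\bar\otimes\cR)p\cong R$.
\end{proof}

Of the two associated inclusions, one is hyperfinite and the other has graph
$A_\infty$. We now obtain both properties at once.

\begin{theorem}\label{generic}
Let $\lambda\ge5$, and assume that there is a self-adjoint unitary vector for $H$.
Then $R$ has a subfactor of index $\lambda$ with principal graph $A_\infty$.
\end{theorem}

\begin{proof}
A \emph{term} is a formal expression obtained from $1$ and countably many variables
by $\mathbb Q(i)$-linear combinations, products, adjoints and a symbol $E$. Given a
tracial inclusion and a sequence of contractions in the larger algebra, we evaluate
terms by reading $E$ as the conditional expectation. The \emph{law} of the sequence
is the function $t\mapsto\tau(t)$. Each term has a norm bound independent of the
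sequence. So the pointwise closure of the set of laws of an inclusion is compact and
metrizable. This closure is the set of laws of the ultrapower, and it can only grow
under an embedding as a commuting square.

Let $P\subseteq Q$ and $B_0\subseteq B_1$ be associated with $R\boxtimes H$ and
$\Gamma(\cR)$. The first is a subfactor of index $\lambda$ with graph $A_\infty$.
The algebra $B_1$ is hyperfinite, being a corner of a matrix algebra over
$\bigoplus p_v\cR p_v$. By Lemmas \ref{model} and \ref{back}, the two inclusions give
the same compact space $\cL$. A term involves only finitely many variables. Hence
the laws of sequences generating $Q$ are dense in $\cL$, and so are the laws of
sequences generating $B_1$.

Each $\ell\in\cL$ determines the tracial algebra $M_\ell$ generated by the values of
all terms, and its subalgebra $N_\ell=E(M_\ell)$. Since $\ell$ is realized in
$P^\omega\subseteq Q^\omega$, we have $E(a)\ge\lambda^{-1}a$ for all positive
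$a\in M_\ell$. Let $C_k$ be the $k$-th Catalan number. Consider the following
countably many conditions on $\ell$, where $\varepsilon>0$ is rational.

(i) A given finite set of terms lies within 2-norm distance less than $\varepsilon$
of a finite dimensional subalgebra of $M_\ell$.

(ii) For some term $t$, the element $a=t^*t$ satisfies
$\|E(a)\|_2^2<(\lambda^{-1}+\varepsilon)\|a\|_2^2$.

(iii) For $C_k+1$ given elementary tensors of terms
$\xi_i\in L^2(M_\ell)^{\otimes_{N_\ell}k}$, there is a convex combination $\Psi$ of
conjugations by unitaries of the form $\exp(iE(t+t^*))$, with $t$ a term, such that
the Gram determinant of the vectors $\Psi\xi_i$ is less than $\varepsilon$.

Condition (i) is open. Indeed, if $\ell_j\to\ell$, then $M_\ell$ embeds in
$\prod_\omega M_{\ell_j}$, and matrix units in an ultraproduct lift to matrix units.
It is dense because $B_1$ is hyperfinite.

Conditions (ii) and (iii) are open, since the scalar products involved are uniform
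limits of traces of terms. They hold whenever the sequence generates $Q$. For (ii),
approximate a projection $e\in Q$ with $E(e)=\lambda^{-1}$ (\cite{Jo}). For (iii),
convex combinations of unitary conjugations approximate strongly the projection onto
the $P$-central vectors, and these form a space of dimension $C_k$.

By Baire's theorem, some $\ell$ satisfies all the conditions. The projection onto
the central vectors is unchanged by composition with $\Psi$, and a projection does
not increase Gram determinants. So (iii) shows that the $N_\ell$-central vectors in
$L^2(M_\ell)^{\otimes_{N_\ell}k}$ form a space of dimension at most $C_k$. For $k=1$
we get $N_\ell'\cap M_\ell=\mathbb C$. By (ii), $N_\ell\ne M_\ell$. Hence both
algebras are $II_1$ factors, and they are hyperfinite by (i).

If $E(a)\ge ca$ for a positive $a$, then $\|E(a)\|_2^2=\tau(aE(a))\ge c\|a\|_2^2$.
So (ii) shows that $\lambda^{-1}$ is the best such constant, and
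$[M_\ell:N_\ell]=\lambda$ by \cite[Theorem 2.2]{PiPo}. Finally, the central vectors
in the $k$-th tensor power form the relative commutant of $N_\ell$ that contains the
Jones projections $e_1,\dots,e_{k-1}$. As $\lambda>4$, these projections already
generate an algebra of dimension $C_k$. Thus the principal graph is $A_\infty$.
\end{proof}

\section{Determination of the unitary vectors closest to their adjoints}

In this section $H$ is any $\delta$-bimodule of type $A_\infty$. We prove that for
$\lambda\ge5$ it has a self-adjoint unitary vector.

Unitary vectors exist, since $X$ and $Y$ have the same dimension over the factor
$A$. They satisfy $\|U\|^2=\delta$. The function
\[
\Phi(U)=\re\langle U,U^*\rangle=\delta-\tfrac12\|U-U^*\|^2
\]
attains its maximum on them, because unitaries lift from the ultrapower and a
maximizing sequence defines an element of it. We fix a maximizer $U$, and put
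\[
W=\rho(U),\qquad x=\rho(U^*)W^*\in\End(X),\qquad y=W^*\rho(U^*)\in\End(Y).
\]
We also write $W$ and $x$ for $W\otimes1$ and $x\otimes1$, and similarly for $y$.
Thus
\[
W\eta=\Ca_Y(U\eta),\qquad W^*\xi=\Ca_X(U^*\xi),\qquad xU=U^*.
\]
Exchanging the two kinds of strings replaces $U,W,x$ by $U^*,W^*,y^*$.

For $h\in Z^{1,1}$ define $Jh$ by $\rho(Jh)=W\rho(h)^*W$, and let
$\Theta h=(Jh)^*$. The map $\Theta$ is linear.

\begin{lemma}\label{second}
The operators $x$ and $y$ are self-adjoint, and for all $h\in Z^{1,1}$
\begin{equation}\label{hess}
-2\re\langle h,\Theta h\rangle\le
\Tr(\rho(h)^*x\rho(h))+\Tr(\rho(h)\,y\rho(h)^*).
\end{equation}
\end{lemma}

\begin{proof}
Let $a=-a^*\in\End(Y)$, and define $U_t$ and $k$ by $\rho(U_t)=We^{ta}$,
$\rho(k)=Wa$. Since $\langle u,v^*\rangle=\langle v,u^*\rangle$, we have
\[
\Phi(U_t)=\Phi(U)+2t\re\Tr(a^*y)+t^2\re\big(\langle k,k^*\rangle-\Tr(a^*ay)\big)+O(t^3).
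\]
Hence $y=y^*$, so $x=WyW^*$ is self-adjoint too, and
$\re\langle k,k^*\rangle\le\Tr(a^*ay)$. Take $a=W^*\rho(h)-\rho(h)^*W$, for which
$k=h-Jh$. Averaging the inequalities for $h$ and for $ih$ gives \eqref{hess}.
\end{proof}

We will test \eqref{hess} on vectors built from two independent halves. Let
$a\in Z_{i,j}$ and $b\in Z_{k,l}$, with $|i-k|=|j-l|=1$, and let $w\in A$ be a
unitary. In $awb^*$, join by nested caps as many strings of $a$ as possible to the
strings of $b^*$ of the same kind. One string of each kind remains. Let
$\{a,b\}_w\in Z^{1,1}$ be the resulting vector, multiplied by
$(d_{\min(i,k)}d_{\min(j,l)})^{1/2}$.

\begin{lemma}\label{schur}
For any finite family of such pairs, there is a sequence of finitely supported
probability measures on the unitaries $w\in A$, along which the averages of
$\langle\{a,b\}_w,\{a',b'\}_w\rangle$ converge to
$\langle a,a'\rangle\langle b',b\rangle$. Here vectors from different $Z_{i,j}$ are
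considered orthogonal.
\end{lemma}

\begin{proof}
Let $a\in F$, $b\in K$, $a'\in F'$, $b'\in K'$. Let $C:F\otimes K\to Z^{1,1}$ and
$C':F'\otimes K'\to Z^{1,1}$ be the two capping maps. Then
\[
\langle C(awb^*),C'(a'wb'^*)\rangle=\langle b^*,w^*Sw\,b'^*\rangle,
\]
where $S=C(a\,\cdot)^*C'(a'\,\cdot):K'\to K$ is a right module map. Consider the
element of minimal 2-norm in the closed convex hull of the conjugates $w^*Sw$, taken
simultaneously for all the $S$ that occur. It is the projection of $S$ onto the
intertwiners. So it is $0$ if $K\ne K'$, and it is the scalar $\Tr(S)/\dim K$ if
$K=K'$.

In the latter case $\Tr(S)=\langle a,Ta'\rangle$, where the intertwiner $T:F'\to F$
is the partial trace of $C^*C'$ over $K$. Again $T=0$ unless $F=F'$, and then
$T=\Tr(C^*C)/\dim F$. By \eqref{ptr},
$\Tr(C^*C)=\Tr(CC^*)=d_{\max(i,k)}d_{\max(j,l)}$. Since
$\dim F\dim K=d_id_jd_kd_l$, the normalization in $\{a,b\}_w$ gives the claim.
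\end{proof}

For a bounded sequence put
$\Lim_n s_n=\lim_{L\to\omega}L^{-1}\sum_{n\le L}s_n$. This mean is invariant under
shifts. A \emph{chain} is a sequence $\alpha_n\in X\otimes Z_{n+1,n}$ with
$\|\alpha_n\|\le1$ and $\langle U\alpha_n,\alpha_{n+1}\rangle\ge0$. Its
\emph{parameters} are
\[
\mathsf g=\Lim_n\|\alpha_n\|^2,\qquad
\mathsf c=\Lim_n\langle\alpha_n,x\alpha_n\rangle,\qquad
\mathsf m=q^{1/2}\Lim_n\langle U\alpha_n,\alpha_{n+1}\rangle .
\]
A \emph{dual chain} $\beta_n\in Y\otimes Z_{n,n+1}$, with parameters
$\mathsf g',\mathsf c',\mathsf m'$, is defined in the same way, using $U^*$ and $y$
in place of $U$ and $x$.

\begin{proposition}\label{twosided}
For every chain and every dual chain,
\[
\mathsf g'(2\mathsf m-\mathsf g-\mathsf c)+\mathsf g(2\mathsf m'-\mathsf g'-\mathsf c')\le0 .
\]
\end{proposition}

\begin{proof}
Let $E_n=Z_{n-1,n}$. We start with arbitrary vectors $a_n\in X\otimes E_n$ and
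$b_n\in Y\otimes E_n$, for $2\le n\le L$. Put $\hat a_n=W^*a_n\in Y\otimes E_n$ and
$\hat b_n=Wb_n\in X\otimes E_n$. Decompose all these vectors by \eqref{wenzl},
applied to the kind of string which comes first. Then
\begin{equation}\label{types}
\begin{aligned}
a_n^+,\hat b_n^+&\in Z_{n-1,n+1},& a_n^-,\hat b_n^-&\in Z_{n-1,n-1},\\
b_n^+,\hat a_n^+&\in Z_{n,n},& b_n^-,\hat a_n^-&\in Z_{n-2,n}.
\end{aligned}
\end{equation}
Let $[a_n,b_n]_w\in Z^{1,1}$ be obtained from $(d_{n-1}d_n)^{1/2}a_nwb_n^*$ by capping
the two copies of $E_n$ with each other. The zigzag relations give
\[
[a_n,b_n]_w=\sum_{\pm,\pm}\{a_n^\pm,b_n^\pm\}_w .
\]
We use the same notation, with the same expansion, when the roles of $X$ and $Y$ are
exchanged. The operator $\rho([a_n,b_n]_w)$ is a sum of operators
$|\xi\rangle\langle\eta|$, with $\xi$ coming from the first string of $a_n$ and
$\eta$ from that of $b_n$. Therefore
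\[
x\rho([a_n,b_n]_w)=\rho([xa_n,b_n]_w),\qquad
\rho([a_n,b_n]_w)y=\rho([a_n,yb_n]_w),
\]
and $\Theta[a_n,b_n]_w=[\hat a_n,\hat b_n]_w$.

Apply \eqref{hess} to $h=\sum_n(-1)^n[a_n,b_n]_w$, and average over $w$ by Lemma
\ref{schur}. By \eqref{types}, only equal indices contribute on the right side, and
only consecutive indices on the left side. Put
\[
M_n(a)=\langle a_n^+,\hat a_{n+1}^-\rangle,\qquad
\Lambda_n(a)=\langle a_{n+1}^-,\hat a_n^+\rangle,
\]
and similarly for $b$. We obtain
\begin{equation}\label{master}
\begin{split}
2\re\sum_{n=2}^{L-1}\Big(M_n(a)&\overline{M_n(b)}+\Lambda_n(a)\overline{\Lambda_n(b)}\Big)\\
&\le\sum_{n=2}^L\Big(\langle a_n,xa_n\rangle\|b_n\|^2+\|a_n\|^2\langle b_n,yb_n\rangle\Big).
\end{split}
\end{equation}
Since $W(\Cu_Ya_n)=Ua_n$ and $W^*(\Cu_Xb_n)=U^*b_n$, we have
\[
M_n(a)=(d_{n-1}/d_n)^{1/2}\langle Ua_n,a_{n+1}\rangle,\qquad
M_n(b)=(d_n/d_{n+1})^{1/2}\langle U^*b_n,b_{n+1}\rangle .
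\]
Also, with $e_n(a)=\frac12(\|a_n^-\|^2+\|\hat a_n^-\|^2)$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{leak}
|M_n(a)|+|\Lambda_n(a)|\le\|a_n\|^2+e_{n+1}(a)-e_n(a),
\end{equation}
and the same holds for $b$.

We now take $b_n=\beta_{n-1}$. To make the two chains independent, we shift the
first one by an arbitrary $j\ge0$. We have
$\alpha_{n+j}\in X\otimes E_n\otimes Z^{j+2,j}$. Expanding in a basis $(\zeta_i)$ of
the last factor, write $\alpha_{n+j}=\sum_ia_n^i\zeta_i^*$, where
$a^i_n\in X\otimes E_n$ is obtained from $\alpha_{n+j}\zeta_i$ by capping. The map
$\alpha_{n+j}\mapsto(a_n^i)_i$ is isometric. It commutes with $x$, with $W^*$, with
left multiplication by $U$, and with a cap on the first two strings of either kind.
In particular
\begin{align*}
\sum_iM_n(a^i)&=(d_{n-1}/d_n)^{1/2}\langle U\alpha_{n+j},\alpha_{n+j+1}\rangle,\\
2\sum_ie_n(a^i)&=\frac{d_{n-1}}{d_n}\|\Ca_X\alpha_{n+j}\|^2
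+\frac{d_{n-2}}{d_{n-1}}\|\Ca_YW^*\alpha_{n+j}\|^2 .
\end{align*}
Sum \eqref{master} and \eqref{leak} over $i$, and apply $\Lim_j$. By shift
invariance, $\Lim_j\sum_iM_n(a^i)\to\mathsf m$ as $n\to\infty$, and
$\Lim_j\sum_ie_n(a^i)$ converges. So \eqref{leak} gives
\[
\limsup_n\Big|\Lim_j\sum_i\Lambda_n(a^i)\Big|\le\mathsf g-\mathsf m .
\]
Likewise \eqref{leak} for $b$ gives
$\Lim_n|\Lambda_n(b)|\le\mathsf g'-\mathsf m'$. Dividing \eqref{master} by $L$ and
letting $L\to\omega$, we get
\[
2\mathsf m\mathsf m'-2(\mathsf g-\mathsf m)(\mathsf g'-\mathsf m')
\le\mathsf c\mathsf g'+\mathsf g\mathsf c',
\]
which is the assertion.
\end{proof}

It remains to construct a chain with $2\mathsf m>\mathsf g+\mathsf c$ when
$U\ne U^*$. The next two lemmas use only the unitarity of $W$.

\begin{lemma}\label{blocks}
On $X\otimes X_n$, the operator norms of $x\iota$ and $xf_{n+1}$ satisfy
\[
\|x\iota\|^2\le1+q^2,\qquad \|xf_{n+1}\|^2\le\delta d_{n+1}/d_n .
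\]
The last bound tends to $1+q^{-2}$.
\end{lemma}

\begin{proof}
We have $x^2=\rho(U^*)\rho(U^*)^*=\Ca_Y(U^*U)$ and $\Ca_X(U^*U)=W^*W=\Cu_Y$. Hence
$\Ca_X(x^2)=\Ca_Y\Cu_Y=\delta$. Insert $f_n=1-\iota\iota^*$, which holds on
$X\otimes X_{n-1}$, in the definition of $\iota:X_{n-1}\to X\otimes X_n$. By the
zigzag relations,
\[
0\le\iota^*x^2\iota=\frac{d_{n-1}}{d_n}
\Big(\delta-\frac{d_{n-2}}{d_{n-1}}f_{n-1}x^2f_{n-1}\Big)\le\delta q=1+q^2 .
\]
This is the first bound. The positivity of the same expression, with $n+2$ in place
of $n$, is the second.
\end{proof}

We define inductively vectors $u_n\in Z_{n,n}$ such that $\rho(u_n):Y_n\to X_n$ is
unitary, starting with $u_0=1$. Given $u_n$, the operator
\[
K_n=\rho(Uu_n):Y_n\otimes Y\longrightarrow X\otimes X_n
\]
is unitary by \eqref{rho}. Its source is $Y_{n+1}\oplus Y_{n-1}$ and its target is
$X_{n+1}\oplus X_{n-1}$. Let $K_{\pm\pm}$ be its four blocks, the first sign
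referring to the target. Since $Y_{n+1}$ and $X_{n+1}$ have the same dimension,
there is a polar decomposition $K_{++}=P_nc_n$ with $P_n$ unitary and
$0\le c_n\le1$. Define $u_{n+1}$ by $\rho(u_{n+1})=P_n$.

Let $\tr=d_{n+1}^{-1}\Tr$ on $\End(Y_{n+1})$, and put
\[
\ell_n=\tr(1-c_n),\qquad B_n=\re\tr(P_n^*xK_nf_{n+1})
=d_{n+1}^{-1}\re\langle u_{n+1},U^*u_n\rangle .
\]
The key point is that the defect at one step controls the defect at the next, with
a gain of $q^2$.

\begin{lemma}\label{frames}
$B_{n-1}\le1-q^{-2}\ell_n$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Unitarity gives $1-|K_{++}|^2=K_{-+}^*K_{-+}$ and
$1-|K_{--}^*|^2=K_{-+}K_{-+}^*$. Therefore
\[
d_{n+1}\ell_n=\Tr(1-|K_{--}^*|)=d_{n-1}-\Tr|K_{--}|.
\]
The operator $\rho(\iota_X\iota_Yu_{n-1})$ is a unitary between the two lower
summands. Hence
\begin{align*}
\Tr|K_{--}|&\ge\re\langle\iota_X\iota_Yu_{n-1},Uu_n\rangle
=\frac{d_{n-1}}{d_n}\re\langle u_{n-1},\Ca_X\Ca_Y(Uu_n)\rangle\\
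&=\frac{d_{n-1}}{d_n}\re\langle U^*u_{n-1},u_n\rangle=d_{n-1}B_{n-1}.
\end{align*}
Thus $1-B_{n-1}\ge(d_{n+1}/d_{n-1})\ell_n\ge q^{-2}\ell_n$.
\end{proof}

The chain will lie between $P_n$ and $K_nf_{n+1}$. The constant that decides the
outcome is
\[
\kappa=2q^{-2}-\frac{11}2+2\sqrt2-\frac{q^2}2-\frac12\sqrt{1+q^{-2}}-1.16\sqrt{1+q^2}.
\]
It is an increasing function of $q^{-2}$, hence of $\lambda$. For $\lambda=5$ we have
$q^{-2}=(3+\sqrt5)/2$, and
\[
\kappa>5.236-5.5+2.828-0.191-0.952-1.364>0.05 .
\]

\begin{proposition}\label{chain}
Assume that $\lambda\ge5$ and $U\ne U^*$. Then there is a chain with $\mathsf g>0$
and $2\mathsf m>\mathsf g+\mathsf c$. The same is true for dual chains.
\end{proposition}

\begin{proof}
We omit the index $n$ when possible. Write $Kf_{n+1}=Pc+V$, where $V=K_{-+}$. Put
\[
r=\Big(\frac{1+c}2\Big)^{1/2},\qquad t=\Big(\frac{1-c}2\Big)^{1/2},\qquad a=2r(1-r).
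\]
These operators commute. We have $2^{-1/2}\le r\le1$, $0\le a\le\frac12$,
$|V|=2rt$ and $\tr(t^2)=\ell_n/2$. Define $\alpha_n\in X\otimes Z_{n+1,n}$ by
\[
\rho(\alpha_n)=d_{n+1}^{-1/2}\,G_n,\qquad G_n=Pr^2+V(2r)^{-1}.
\]
We estimate the three parameters in turn. Since $G^*G=r^4+t^2$,
\begin{equation}\label{e1}
\|\alpha_n\|^2=1-\tr(r^2t^2)\ge\tfrac34 .
\end{equation}

Next, using $r^4-c=t^4$ and the self-adjointness of $x$, we find
\[
\langle\alpha_n,x\alpha_n\rangle-B_n=\tr(P^*xP\,t^4)+\re\tr(\Xi^*xV),\qquad
\Xi=P(r-1)+V(2r)^{-2}.
\]
The operators $|\Xi|$ and $|V|$ commute, and
\[
|\Xi|^2|V|^2=t^4\Big(1+4r^2\frac{1-r}{1+r}\Big)\le(1.16)^2t^4,
\]
because $r^2(1-r)/(1+r)$ decreases on $[2^{-1/2},1]$. The range of $V$ lies in
$\iota X_{n-1}$. Using the polar decompositions of $\Xi$ and $V$, and Lemmas
\ref{blocks} and \ref{frames}, we get
\begin{equation}\label{e2}
\langle\alpha_n,x\alpha_n\rangle\le1-2q^{-2}\tr(t_{n+1}^2)
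+\Big(\frac{\delta d_{n+1}}{d_n}\Big)^{1/2}\tr(t_n^4)+1.16\sqrt{1+q^2}\,\tr(t_n^2).
\end{equation}

Finally, let $T=K^*G$, and let $f$ be the projection of $Y_n\otimes Y$ onto
$Y_{n+1}$. Then $T=Tf$, and
\[
\psi:=fT=cr^2+2rt^2=f-t^2(1-a).
\]
The remaining part $T'=(1-f)T$ satisfies
\[
T'^*T'=G^*G-\psi^2=t^2(1-ra)^2\le t^2(1-a)=f-\psi,
\]
where we used $2r-r^2a\ge1$. Expanding $|T'-\frac12(1-f)|^2\ge0$ gives
$\re T'\le T'^*T'+\frac14(1-f)$. Hence
\begin{equation}\label{reT}
\re T\le f+\tfrac14(1-f).
\end{equation}

The range of $G_{n+1}$ lies in $X\otimes X_{n+1}$. So only the part $P_nr_n^2$ of
$G_n$ contributes to $\langle U\alpha_n,\alpha_{n+1}\rangle$, and \eqref{rho} gives
\[
\Big(\frac{d_{n+1}}{d_{n+2}}\Big)^{1/2}\langle U\alpha_n,\alpha_{n+1}\rangle
=\frac1{d_{n+2}}\Tr\big((r_n^2\otimes1)T_{n+1}\big).
\]
Write $r_n^2=1-t_n^2$, and apply \eqref{reT} at level $n+1$, together with
\eqref{ptr}. We obtain
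\begin{equation}\label{e3}
\Big(\frac{d_{n+1}}{d_{n+2}}\Big)^{1/2}\re\langle U\alpha_n,\alpha_{n+1}\rangle
\ge1-\tr\big(t_{n+1}^2(1-a_{n+1})\big)-\Big(1+\frac{q^2}4\Big)\tr(t_n^2).
\end{equation}

Multiply the $\alpha_n$ successively by scalars of modulus one, so that
$\langle U\alpha_n,\alpha_{n+1}\rangle\ge0$. This does not affect \eqref{e1} or
\eqref{e2}, and it preserves \eqref{e3}. We now have a chain, with
$\mathsf g\ge\frac34$. Put $\nu=\sqrt{1+q^{-2}}$. By \eqref{e1}, \eqref{e2},
\eqref{e3} and the shift invariance of $\Lim$,
\[
2\mathsf m-\mathsf g-\mathsf c\ge\Lim_n\tr\Big(t^2\Big[2q^{-2}-4-\frac{q^2}2
-1.16\sqrt{1+q^2}+2a+r^2-\nu t^2\Big]\Big).
\]
The function $2a+r^2-\nu t^2=4r-(3-\nu)r^2-\nu$ increases on $[0,1]$, since $\nu>1$.
Its value at $r=2^{-1/2}$ is $2\sqrt2-\frac32-\frac\nu2$. So the expression in square
brackets is at least $\kappa$, and
\[
2\mathsf m-\mathsf g-\mathsf c\ge\frac\kappa2\Lim_n\ell_n .
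\]
This proves the assertion if $\Lim_n\ell_n>0$.

Suppose that $\Lim_n\ell_n=0$. Then $\mathsf g=1$ and $\mathsf m\ge1$. Moreover
$\tr|G_n-P_n|^2=\tr(t^4+t^2)\le\ell_n$, so by \eqref{ptr}
\[
\mathsf c=\Lim_n\tr(P_n^*xP_n)=\delta^{-1}\Tr(x)=\delta^{-1}\Phi(U)<1 .
\]
Thus again $2\mathsf m>\mathsf g+\mathsf c$.

The statement for dual chains follows by exchanging the two kinds of strings.
\end{proof}

Propositions \ref{twosided} and \ref{chain} are incompatible unless $U=U^*$. We have
proved the following.

\begin{theorem}\label{selfadjoint}
If $\lambda\ge5$, then every $\delta$-bimodule of type $A_\infty$ has a self-adjoint
unitary vector.
\end{theorem}

Together with Theorem \ref{generic}, this gives our main result.

\begin{corollary}\label{main}
For every real number $\lambda\ge5$, the hyperfinite $II_1$ factor has an
irreducible subfactor of index $\lambda$ with principal graph $A_\infty$.
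\end{corollary}

\begin{remark}
The hypothesis $\lambda\ge5$ was used twice: in Lemma \ref{graph}, and in the
inequality $\kappa>0$. The proof of Theorem \ref{generic} applies to any index for
which there is a graph as in Lemma \ref{graph}, so the second use is the essential
one. The constant $\kappa$ changes sign between $\lambda=4.97$ and $\lambda=4.98$.
Reaching $2+\sqrt5$ along these lines would therefore require other test vectors in
\eqref{hess}. We do not know whether Theorem \ref{selfadjoint} holds for all
$\lambda>4$.
\end{remark}

\end{document}
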